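\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Nearly perfect matchings in regular $3$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
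A $3$-graph is \emph{linear} if any two of its edges share at most one vertex. Alon, Kim and Spencer proved in 1997 that every $d$-regular linear $3$-graph of order $n$ has a matching which misses $O(nd^{-1/2}\log^{3/2}d)$ vertices, while divisibility obstructions force only $\Omega(n/d)$ vertices to be missed. We close this gap up to a polylogarithmic factor: there is always a matching which misses at most $(n/d)\log^{O(1)}n$ vertices. More generally, if the maximum codegree is at most $\Delta$, then we obtain the bound $(n\Delta/d)\log^{O(1)}n$, in which the factor $n\Delta/d$ is again best possible. No quasi-randomness or expansion of the $3$-graph is assumed.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{$k$-graph} $H=(V,E)$ consists of a finite set $V$ and a family $E$ of $k$-subsets of $V$. We call $H$ \emph{$d$-regular} if each vertex lies in exactly $d\ge1$ edges. The \emph{maximum codegree} $\Delta_2(H)$ is the largest number of edges through two distinct vertices, and $H$ is \emph{linear} if $\Delta_2(H)\le1$. A \emph{matching} $M$ is a set of disjoint edges. We write $V(M)$ for their union, and say that $M$ \emph{misses} the other vertices. All logarithms are natural.

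This paper concerns the number of vertices missed by a largest matching in a regular $3$-graph. Two old special cases are the Ryser--Brualdi--Stein problem on transversals in Latin squares and Brouwer's problem on matchings in Steiner triple systems.

\subsection{Matchings in regular hypergraphs}
The nibble method of R\"odl~\cite{Rodl} shows that a regular $k$-graph with small codegrees has a matching which misses $o(n)$ vertices. For linear $3$-graphs, the following quantitative form is known.

\begin{thm}[Alon, Kim and Spencer~\cite{AKS}]\label{thm:AKS}
Every $d$-regular linear $3$-graph of order $n$ with $d\ge2$ has a matching which misses $O(nd^{-1/2}\log^{3/2}d)$ vertices.
\end{thm}

Kostochka and R\"odl~\cite{KR} and Vu~\cite{Vu} obtained bounds with the same exponent for larger codegrees, with $d/\Delta_2(H)$ in place of $d$. The exponent $1/2$ is the natural limit of the nibble, because in a random vertex set of density much less than $d^{-1/2}$ almost every vertex is isolated. The standard lower bound, which comes from a parity obstruction, is much smaller.

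\begin{prop}\label{prop:lower}
Let $q$ be even, let $\Delta$ be odd, and let $d=q\Delta^2$. For each positive multiple $n$ of $3q\Delta$, there is a $d$-regular $3$-graph $H$ of order $n$ with $\Delta_2(H)=\Delta$ in which every matching misses at least $n\Delta/d$ vertices.
\end{prop}

This leaves the following problem, which goes back to~\cite{AKS}; see also~\cite{KKMO,Keevash}.

\begin{prob}\label{prob:main}
What is the correct exponent of $d$ in Theorem~\ref{thm:AKS}? In particular, is the lower bound $n/d$ close to the truth?
\end{prob}

We show that the lower bound is correct up to a polylogarithmic factor.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every $d$-regular $3$-graph $H$ of order $n$ with $\Delta_2(H)\le\Delta$ has a matching which misses at most
\[
\frac{n\Delta}{d}\,(\log n)^C
\]
vertices.
\end{thm}

For linear $3$-graphs the bound is $n/d^{1-o(1)}$ whenever $d$ grows faster than every power of $\log n$. So in this whole range the exponent in Problem~\ref{prob:main} is $1$. We do not prove the bound $O(n/d)$, and Theorem~\ref{thm:main} says nothing when $d/\Delta\le(\log n)^C$.

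Applying the theorem to the $3$-graph of (row, column, symbol) triples of an array gives the next result. A \emph{partial transversal} is a set of cells with distinct rows, distinct columns and distinct symbols.

\begin{cor}
Let an $n\times n$ array be filled with $n$ symbols, each appearing exactly $n$ times in total and at most $\Delta$ times in any row or column. Then it has a partial transversal of size at least $n-\Delta(\log 3n)^C$.
\end{cor}

\subsection{Index vectors and quasi-randomness}
Our argument has a loose parallel in the work of Ding, Han, Sun, Wang and Zhou~\cite{DHSWZ} on tilings of dense quasi-random hypergraphs, which builds on the lattice method of Keevash and Mycroft~\cite{KM} and Han~\cite{Han}. In~\cite{DHSWZ}, a counting argument divides the vertices into few classes, so that an uncovered set matters only through its \emph{index vector}, the list of its intersection sizes with the classes. Quasi-randomness then supplies the \emph{transferrals} which correct this vector.

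These notions have analytic analogues in our proof. Our host is sparse and arbitrary, so it is the uncovered set $U$ that we keep quasi-random. Its index vector will be $P\one_U$, where $P$ is the transition matrix of the random walk on $H$. The bound on the number of classes corresponds to the inequality $\tr P^2\le n\Delta/(2d)$, and this is the source of the main term in Theorem~\ref{thm:main}. Since we have no absorbers, we correct the index vector repeatedly while $U$ shrinks. No lemma from~\cite{DHSWZ} is needed.

\subsection{Related work}
For $k\ge4$, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} improved the nibble exponent $1/(k-1)$ by a small constant, by augmenting the matching that the nibble produces. Gould and Kelly~\cite{GK} gave bounds in terms of the whole codegree sequence. We are not aware of an earlier improvement of the exponent $1/2$ for general regular linear $3$-graphs.

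Much more is known for Latin squares and Steiner triple systems. For these, Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} found matchings which miss $O(\log n/\log\log n)$ vertices, and Montgomery~\cite{Mont} reduced this to a constant. Theorem~\ref{thm:main} does not improve those results. Our augmenting walks descend from the alternating paths in unused colours of Woolbright~\cite{Wool} and Brouwer, de Vries and Wieringa~\cite{BVW}. The idea that a random-like set of unused colours spans an expander, in which such paths are short, is from~\cite{KPSY}. Section~\ref{sec:initial} is a standard nibble with waste, as in~\cite{AKS}. Lemma~\ref{lem:energy}(ii) is an analogue of the formula for the sum of effective resistances used in spectral sparsification~\cite{SS}.

\subsection*{Organization}
Section~\ref{sec:ideas} outlines the argument and proves Proposition~\ref{prop:lower}. Section~\ref{sec:tools} collects the tools and states two main lemmas, from which we derive Theorem~\ref{thm:main} in Section~\ref{sec:main}. The two lemmas are proved in Sections~\ref{sec:initial} and~\ref{sec:transferral}. We close with some open problems.

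\section{Proof ideas and a proof of Proposition~\ref{prop:lower}}\label{sec:ideas}

\subsection{Proof ideas}
Suppose for simplicity that $H$ is linear. Let $M$ be a matching whose uncovered vertices, or \emph{holes}, form a random-like set of density $\eps$. When $\eps$ is below $d^{-1/2}$, few edges consist of three holes. However, every vertex still lies in about $2\eps d$ edges which contain a hole, and these edges form alternating walks with $M$.

We use two kinds of walks. Switching along a \emph{long} walk covers many old holes and creates almost the same number of fresh ones. Switching along a \emph{short} walk which joins two fresh holes increases the size of the matching by one. With suitable frequencies, the gain from the short walks exceeds the loss from the long ones.

The difficulty is to keep the holes evenly spread while their number decreases. We spend a small part of the gain on adding and removing single edges, with probabilities that cancel the current error in the index vector. This plays the role of the transferrals. Not every error can be cancelled, as Proposition~\ref{prop:lower} shows, but the trace bound implies that the remaining part has $\ell_1$-norm about $n/d$. We pay for that part by abandoning vertices. As a result, the deviation of the holes from uniformity is an exact martingale after rescaling.

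\subsection{A proof of Proposition~\ref{prop:lower}}
We blow up the cyclic Latin square of even order. Take the vertex set $\{1,2,3\}\times\ZZ_q\times\{1,\dots,\Delta\}$, and call the second coordinate of a vertex its label. Three vertices form an edge if their first coordinates are distinct and their labels sum to zero. This $3$-graph is $q\Delta^2$-regular and has maximum codegree $\Delta$. The sum of all labels is $3\Delta q(q-1)/2$, which is nonzero in $\ZZ_q$. So there is no perfect matching, and every matching misses at least three vertices. Now take $n/(3q\Delta)$ disjoint copies. \qed

\section{Tools}\label{sec:tools}
From now on $H=(V,E)$ is as in Theorem~\ref{thm:main}. Set
\[
D=d/\Delta,\quad w=1/d,\quad \Lambda=\lceil\log n\rceil,\quad p=\Lambda^6/D,\quad \lambda=\Lambda^{-2},\quad \eta=\Lambda^{-6}.
\]
Note that $D\le n$. We may assume that $n$ is large and $D\ge\Lambda^{90}$, as otherwise the theorem is trivial for large $C$.

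All implicit constants are absolute, and $a\lesssim b$ means $a\le\Lambda^{O(1)}b$. A quantity is \emph{negligible} if it is $n^{-\omega(1)}$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with negligible probability. These bounds are uniform, and we take union bounds over polynomially many events without comment.

\subsection{The index vector}
Let $\partial\colon\RR^E\to\RR^V$ be the incidence map, $\partial f(v)=\sum_{e\ni v}f(e)$. For $x\in\RR^V$, let $N(x)$ be the symmetric matrix with zero diagonal and entries
\[
N(x)(a,b)=\frac w2\sum_{u:\{a,u,b\}\in E}x(u),
\]
and put $P=N(\one)$. Then $P$ is symmetric and stochastic, its entries are at most $1/(2D)$, and
\begin{equation}\label{eq:lap}
N(x)\one=Px,\qquad w\,\partial\partial^{\mathsf T}=I+2P.
\end{equation}
We write $\|\cdot\|$ for the operator norm of a matrix and put
\[
\|x\|_*=\max\{\|Px\|_\infty,\|N(x)\|\}.
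\]
The norm of a symmetric matrix is at most its largest absolute row sum, so $\|x\|_*\le\|P|x|\|_\infty$.

\begin{defi}
A \emph{state} is a triple $(M,U,\eps)$, where $M$ is a matching, $U\subseteq V\setminus V(M)$ and $\eps>0$. The vertices of $U$ are \emph{holes}, and those of $S=V\setminus(V(M)\cup U)$ are \emph{abandoned}. The state is \emph{quasi-random} if
\begin{itemize}
\item[(Q1)] $\Lambda^{72}/D\le\eps\le\Lambda^{-9}$;
\item[(Q2)] $\|\one_U-\eps\one\|_*\le\Lambda^{30}\sqrt{\eps/D}$;
\item[(Q3)] $\|P\one_{V\setminus V(M)}\|_\infty\le\eta$.
\end{itemize}
Its \emph{defect} is
\[
\df(U,\eps)=\min\big\{\|P\one_U-\eps\one-\partial f\|_1:\ f\in\RR^E,\ \|f\|_\infty\le\eta\eps w\big\}.
\]
\end{defi}

Thus the defect measures the error in the index vector that small edge weights cannot correct. To bound it, let $(I+2P)^+$ be the pseudoinverse of the positive semidefinite matrix $I+2P$, and put
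\[
\Gamma=P\big((I+2P)^+\big)^{1/2},\qquad \gamma_e=\|\Gamma\partial\one_{\{e\}}\|_2^2\quad(e\in E).
\]

\begin{lemma}\label{lem:energy}
The following statements hold.
\begin{itemize}
\item[(i)] $\|\Gamma\partial f\|_2^2\le\|f\|_2^2/w$ for all $f\in\RR^E$.
\item[(ii)] $\sum_e w\gamma_e\le n/(2D)$.
\item[(iii)] If a random vector $F\in\RR^E$ satisfies $\Var\langle z,F\rangle\le\sum_e a_ez_e^2$ for all $z\in\RR^E$, then $\EE\|\Gamma\partial(F-\EE F)\|_2^2\le\sum_ea_e\gamma_e$.
\item[(iv)] If $\one_U-\eps\one=y+z$ with $y\in\im\partial$, then $\df(U,\eps)\le3\|\Gamma y\|_2^2/(\eta\eps)+\|Pz\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{eq:lap}, $w(\Gamma\partial)(\Gamma\partial)^{\mathsf T}\preceq P^2\preceq I$. This gives (i). Taking traces gives (ii), since $\tr P^2=\sum_{a,b}P(a,b)^2\le n/(2D)$. For (iii), apply the hypothesis to each row of $\Gamma\partial$ and sum.

For (iv), let $f_0=w\partial^{\mathsf T}(I+2P)^+Py$. The space $\im\partial=\im(I+2P)$ is invariant under $P$. Hence $\partial f_0=Py$ and $\|f_0\|_2^2=w\|\Gamma y\|_2^2$. Obtain $f$ from $f_0$ by replacing each entry of absolute value greater than $\eta\eps w$ by zero. Then
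\[
\|\partial(f_0-f)\|_1\le3\|f_0-f\|_1\le\frac{3\|f_0\|_2^2}{\eta\eps w}.\qedhere
\]
\end{proof}

\subsection{Probabilistic tools}
We use Chernoff's inequality in the following form: if $X$ is a sum of independent variables in $[0,c]$ and $t\ge6\EE X$, then $\PP(X\ge t)\le2^{-t/c}$. We use the Efron--Stein inequality~\cite[Theorem 3.1]{BLM} in the following form: if $X$ is a function of independent indicator variables, and $X^{(i)}$ is its value when the $i$th indicator is set to zero, then
\begin{equation}\label{eq:ES}
\Var X\le\sum_i\EE(X-X^{(i)})^2.
\end{equation}

\begin{lemma}\label{lem:azuma}
Let $a_1,\dots,a_k$ be an adapted sequence of random vectors in $\RR^V$, where $k$ and the absolute values of all entries are at most $n^{O(1)}$. Let $c_1,\dots,c_k$ be numbers with $\sum c_i^2\ge n^{-O(1)}$. Suppose that, given any history, w.v.h.p.\ $\|a_i\|_*\le c_i$. Then w.v.h.p.
\[
\Big\|\sum_i\big(a_i-\EE[a_i\mid\text{\rm past}]\big)\Big\|_*\le\Lambda\Big(\sum_ic_i^2\Big)^{1/2}.
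\]
The same holds for real variables and the absolute value.
\end{lemma}

\begin{proof}
The matrix Azuma inequality~\cite[Theorem 7.1]{Tropp} states that symmetric $m\times m$ martingale differences $A_i$ with $\|A_i\|\le b_i$ satisfy $\PP(\|\sum A_i\|\ge t)\le2m\exp(-t^2/(8\sum b_i^2))$. Now $\|x\|_*$ is the norm of the block diagonal matrix with blocks $N(x)$ and $\operatorname{diag}(Px)$. Replace $a_i$ by zero when $\|a_i\|_*>c_i$. W.v.h.p.\ this changes no $a_i$, and it changes the conditional means negligibly. Apply the inequality with $b_i=2c_i$ and $t=\frac\Lambda2(\sum c_i^2)^{1/2}$.
\end{proof}

\subsection{Two main lemmas}
The first lemma provides a starting state.

\begin{lemma}[Initial matching]\label{lem:initial}
There are $\eps_0\in[\Lambda^{-9}/2,\Lambda^{-9}]$ and a random matching $M_0$ such that $x_0=\one_{V\setminus V(M_0)}-\eps_0\one$ satisfies the following.
\begin{itemize}
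\item[(I1)] W.v.h.p.\ $\|x_0\|_*\le\Lambda^{25}/\sqrt D$.
\item[(I2)] $\PP(e\in M_0)\le2w$ for all $e\in E$, and $\EE x_0(v)\le\eps_0$ for all $v\in V$.
\item[(I3)] $x_0=y_0+z_0$, where $y_0\in\im\partial$, $\EE\|\Gamma y_0\|_2^2\lesssim n/D$ and $\EE\|z_0\|_1\lesssim n/D$.
\end{itemize}
\end{lemma}

The second lemma reduces the density of the holes at a cost controlled by the defect. For a state $(M,U,\eps)$, define $h\in\RR^E$ by $h(e)=w|e\cap U|/\eps$.

\begin{lemma}[Transferral Lemma]\label{lem:transferral}
For each $\eps$ satisfying {\rm(Q1)} there are $\delta\in(0,1)$ and $\eps'\ge(1-\delta)\eps$ with $2\lambda p\le\eps-\eps'\le3\lambda p$ such that the following holds. Given a quasi-random state $(M,U,\eps)$, there are a random state $(M',U',\eps')$ with abandoned set $S'$, and random vectors $F\in\ZZ^E$ and $\rho\in\ZZ^V$, such that $\one_{U'}=\one_U-\partial F+\rho$ and
\begin{itemize}
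\item[(T1)] $\EE(\one_{U'}-\eps'\one)=(1-\delta)(\one_U-\eps\one)$;
\item[(T2)] w.v.h.p.\ $\|P\one_{U\triangle U'}\|_\infty+\|P\one_{V(M)\setminus V(M')}\|_\infty=O(p)$;
\item[(T3)] $\PP(e\in M'\setminus M)\le3p(h(e)+w)$ for all $e\in E$;
\item[(T4)] $\Var\langle z,F\rangle\lesssim p\sum_e\big(h(e)+w+\one_M(e)\big)z_e^2$ for all $z\in\RR^E$;
\item[(T5)] $\EE\|\rho\|_1+\EE|S'\setminus S|\le O(p)|S|+\Lambda^{O(1)}\dfrac p\eps\Big(\dfrac nD+\df(U,\eps)\Big)$;
\item[(T6)] $\EE\|P\rho\|_2^2\le O(p)\,\EE\|\rho\|_1+n^{-\omega(1)}$.
\end{itemize}
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Take $M_0$ and $\eps_0$ from Lemma~\ref{lem:initial}, and let $U_0=V\setminus V(M_0)$, so that $S_0=\emptyset$. Iterating the map $\eps\mapsto\eps'$ of Lemma~\ref{lem:transferral} gives deterministic sequences $\eps_t$ and $\delta_t$. Let $k$ be the first index with $\eps_k<2\Lambda^{72}/D$. Then (Q1) holds for all $t\le k$. Since $\eps_t-\eps_{t+1}\ge2\lambda p$,
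\begin{equation}\label{eq:time}
kp\le\Lambda^{-7}\qquad\text{and}\qquad\sum_{t<k}\frac p{\eps_t}\le\frac1{2\lambda}\log\frac{\eps_0}{\eps_k}\le\Lambda^3.
\end{equation}
For $s\le t$ put $c_{s,t}=\prod_{i=s}^{t-1}(1-\delta_i)$. Then $c_{s,t}\le\eps_t/\eps_s$, and hence
\begin{equation}\label{eq:squares}
\sum_{s=1}^tc_{s,t}^2\le1+\frac{\eps_t}{2\lambda p}\le\frac{\eps_t}{\lambda p}.
\end{equation}

For $t=0,\dots,k-1$, we apply Lemma~\ref{lem:transferral} to $(M_t,U_t,\eps_t)$ and obtain the next state together with $F_{t+1}$ and $\rho_{t+1}$. If we meet a state which is not quasi-random, then we stop, keep the matching and the holes unchanged, and set all later $F_s$ and $\rho_s$ to zero. Let $\mathcal G_t$ be the event that the states numbered $0,\dots,t$ are quasi-random. Write $\widehat F_s=F_s-\EE[F_s\mid\text{past}]$, define $\widehat\rho_s$ similarly, and put
\[
y_t=c_{0,t}y_0-\sum_{s=1}^tc_{s,t}\partial\widehat F_s,\qquad z_t=c_{0,t}z_0+\sum_{s=1}^tc_{s,t}\widehat\rho_s,\qquad x_t=y_t+z_t.
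\]
By (T1), $x_t=\one_{U_t}-\eps_t\one$ on $\mathcal G_{t-1}$. After stopping, $x_t$ only shrinks, so always $\|x_t\|_\infty\le1$.

\begin{claim}\label{cl:good}
W.v.h.p.\ $\mathcal G_k$ holds.
\end{claim}

\begin{proof}
The vector $\widehat\rho_s-\partial\widehat F_s$ is $\one_{U_s}-\one_{U_{s-1}}$ minus its conditional mean. By (I1), (T2), \eqref{eq:squares} and Lemma~\ref{lem:azuma}, w.v.h.p.\ for all $t\le k$,
\[
\|x_t\|_*\le\frac{\eps_t}{\eps_0}\cdot\frac{\Lambda^{25}}{\sqrt D}+O(\Lambda p)\sqrt{\frac{\eps_t}{\lambda p}}\le\Lambda^{30}\sqrt{\frac{\eps_t}D}.
\]
By (I1), (T2) and~\eqref{eq:time}, w.v.h.p.\ also $\|P\one_{V\setminus V(M_t)}\|_\infty\le2\eps_0+O(kp)\le\eta$ for all $t\le k$. So (Q2) and (Q3) follow by induction on $t$.
\end{proof}

Let
\[
R=\sum_{t=1}^k\big(\EE\|\rho_t\|_1+\EE|S_t\setminus S_{t-1}|\big).
\]
This is finite, and $\EE|S_t|\le R$ for all $t$.

\begin{claim}\label{cl:defect}
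For every $t<k$ we have $\EE[\one_{\mathcal G_t}\df(U_t,\eps_t)]\lesssim n/D+\sqrt{nR/D}$.
\end{claim}

\begin{proof}
By (I2), $\EE x_s(v)=c_{0,s}\EE x_0(v)\le\eps_s$. With Claim~\ref{cl:good} this gives $\PP(v\in U_s)\le3\eps_s$. So the vector $h_s$ of the $s$th state satisfies $\EE h_s(e)\le9w$. By (I2), (T3) and~\eqref{eq:time}, it follows that $\PP(e\in M_s)\le3w$. Now apply (T4) and Lemma~\ref{lem:energy}(iii) conditionally on the past, and take expectations. By Lemma~\ref{lem:energy}(ii),
\[
\EE\|\Gamma\partial\widehat F_s\|_2^2\lesssim p\sum_ew\gamma_e\le pn/D.
\]
Martingale differences are orthogonal, so (I3) and~\eqref{eq:squares} yield
\[
\EE\|\Gamma y_t\|_2^2\lesssim\frac{\eps_t^2}{\eps_0^2}\cdot\frac nD+\frac{\eps_t}{\lambda p}\cdot\frac{pn}D\lesssim\frac{\eps_tn}D.
\]
Similarly, (I3), (T6) and the Cauchy--Schwarz inequality give
\[
\EE\|Pz_t\|_1\le\EE\|z_0\|_1+\Big(n\sum_{s=1}^t\EE\|P\rho_s\|_2^2\Big)^{1/2}\lesssim\frac nD+\sqrt{\frac{nR}D}.
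\]
The claim follows from Lemma~\ref{lem:energy}(iv).
\end{proof}

Summing (T5) over all rounds and using~\eqref{eq:time} and Claim~\ref{cl:defect}, we obtain
\[
R\le O(\Lambda^{-7})R+\Lambda^{O(1)}\big(n/D+\sqrt{nR/D}\big).
\]
Hence $R\lesssim n/D$. The expected number of vertices missed by $M_k$ is therefore
\[
\EE|U_k|+\EE|S_k|\le3\eps_kn+R\lesssim n/D.
\]
This proves the theorem. \qed

\section{Proof of Lemma~\ref{lem:initial}}\label{sec:initial}
Put $\zeta=\Lambda^{23}/\sqrt D$ and $\theta_j=(1-p)^j$. Let $J$ be the first index with $\theta_J\le\Lambda^{-9}$, and let $\eps_0=\theta_J$. Note that $pJ\le\Lambda$ and $p\le\zeta\le\Lambda^{-22}$.

We construct sets $V=W_0\supseteq\dots\supseteq W_J$. Given $W_j$, let
\[
g_j(v)=w\theta_j^{-2}\,|\{e\ni v:e\setminus\{v\}\subseteq W_j\}|\qquad(v\in V).
\]
Call round $j$ \emph{regular} if $|g_i(v)-1|\le\zeta$ for all $i\le j$ and all $v$. In a regular round, pick each edge inside $W_j$ independently with probability $(1-\zeta)pw\theta_j^{-2}$. In any other round, pick no edge. Each $v\in W_j$ lies in a picked edge with probability at most $p$. In addition, \emph{waste} each $v\in W_j$ independently, with the probability which makes $v$ wasted or contained in a picked edge with probability exactly $p$. In a regular round the waste probability is $O(\zeta p)$. Obtain $W_{j+1}$ by deleting the wasted vertices and the vertices of the picked edges. Finally, let $M_0$ consist of the picked edges which meet no other picked edge.

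Fix the history before round $j$. Chernoff's inequality shows that w.v.h.p.
\begin{equation}\label{eq:killed}
\|P\one_{W_j\setminus W_{j+1}}\|_\infty=O(p).
\end{equation}
If $A\subseteq W_j$ and $|A|\le3$, then at most $3\Delta$ edges contain two vertices of $A$. Hence
\begin{equation}\label{eq:survive}
\PP(A\subseteq W_{j+1}\mid\text{past})=(1-p)^{|A|}\big(1+O(p\Lambda^{18}/D)\big).
\end{equation}
So in a regular round, $g_{j+1}(v)-g_j(v)$ has conditional mean $O(p\Lambda^{18}/D)$, and by~\eqref{eq:killed} it is $O(p\Lambda^{18})$ w.v.h.p. We have $g_0=\one$ and $\Lambda^{19}p\sqrt J=o(\zeta)$. Thus Lemma~\ref{lem:azuma}, applied up to the first irregular round, shows that w.v.h.p.\ all rounds are regular.

\emph{Proof of {\rm(I1)} and {\rm(I2)}.}
The vectors $\one_{W_j}/\theta_j$ form a martingale. By~\eqref{eq:killed} and Lemma~\ref{lem:azuma}, w.v.h.p.\ $\|\one_{W_J}-\eps_0\one\|_*=O(\Lambda p\sqrt J)\le\zeta$. Let $X=V\setminus(V(M_0)\cup W_J)$. In a regular round, a vertex enters $X$ with probability $O(\zeta p+p^2)=O(\zeta p)$. Therefore $\PP(v\in X)=O(\zeta\Lambda)\le\eps_0$. Also, \eqref{eq:killed} and Lemma~\ref{lem:azuma} give $\|P\one_X\|_\infty=O(\zeta\Lambda)$ w.v.h.p. As $x_0=\one_{W_J}-\eps_0\one+\one_X$, this proves (I1) and the second part of (I2). By~\eqref{eq:survive} we have $\PP(e\subseteq W_j)\le2\theta_j^3$, so $\PP(e\in M_0)\le2w\sum_{j<J}p\theta_j\le2w$.

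\emph{Proof of {\rm(I3)}.}
Let $B_j\in\{0,1\}^E$ indicate the edges picked in round $j$, let $B=\sum_jB_j$, and put
\[
y_0=\partial\big((1-\eps_0)w\one-B\big),\qquad z_0=\partial(B-\one_{M_0}).
\]
Then $x_0=y_0+z_0$. A picked edge meets another one with probability at most $3p$, so $\EE\|z_0\|_1=O(pn)\lesssim n/D$.

Let $I_j(e)=\theta_j^{-3}$ if $e\subseteq W_j$, and $I_j(e)=0$ otherwise. In a regular round, $\EE[B_j\mid\text{past}]=(1-\zeta)p\theta_jwI_j$. Since $\sum_{j<J}p\theta_j=1-\eps_0$, w.v.h.p.
\[
(1-\eps_0)w\one-B=\zeta(1-\eps_0)w\one-\sum_{j<J}\big(B_j-\EE[B_j\mid\text{past}]\big)-(1-\zeta)\sum_{j<J}p\theta_jw(I_j-\one).
\]
All these vectors are polynomially bounded. So by Lemma~\ref{lem:energy}(i), it suffices to show that each of the three terms $f$ on the right satisfies $\EE\|\Gamma\partial f\|_2^2\lesssim n/D$. For the first term, Lemma~\ref{lem:energy}(i) gives the bound $\zeta^2n\lesssim n/D$. For the second, the picks in a round are conditionally independent, so we get the bound $\sum_e2w\gamma_e\le n/D$.

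For the third term it suffices, by convexity, to treat $w(I_j-\one)$ for each $j$. By~\eqref{eq:survive}, this vector is the sum of the martingale differences $w(I_{i+1}-\EE[I_{i+1}\mid\text{past}])$ over $i<j$, plus a vector whose entries have absolute value $\lesssim w/D$. Lemma~\ref{lem:energy}(i) handles the latter vector. Now fix $z\in\RR^E$. Cancelling one pick or waste in round $i$, with vertex set $A$, changes $\langle z,wI_{i+1}\rangle$ by an amount whose square is at most
\[
\eps_0^{-6}\Big(\sum_{e\cap A\ne\emptyset}w|z_e|\Big)^2\le3\eps_0^{-6}\sum_{e\cap A\ne\emptyset}wz_e^2.
\]
The expected number of picks and wastes in round $i$ which meet a given edge is $O(p)$. So by~\eqref{eq:ES}, the conditional variance of $\langle z,wI_{i+1}\rangle$ is $\lesssim p\sum_ewz_e^2$. By Lemma~\ref{lem:energy}(ii) and (iii), the martingale differences contribute $\lesssim Jpn/D\lesssim n/D$ in total. \qed

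\section{Proof of Lemma~\ref{lem:transferral}}\label{sec:transferral}
Set $\ell=\Lambda^3$, $L=5\Lambda$ and
\[
\kappa=\Lambda^{-5/2}p,\quad\alpha=(2+\lambda L)p,\quad\beta=3\alpha-2\lambda p,\quad\delta=\frac{\alpha+\kappa}\eps+\beta,\quad\sigma=\alpha-2\lambda p-3\kappa.
\]
Then $0<\sigma\le3p$ and $\sigma\le\delta\le4p/\eps<1$. Define
\[
\eps'=(1-\delta)\eps+\sigma=\eps-2\lambda p-4\kappa-\beta\eps.
\]
These values of $\delta$ and $\eps'$ satisfy the required inequalities.

Fix a quasi-random state $(M,U,\eps)$ and let $T=V\setminus V(M)$. By (Q1) and (Q2), we have $\|\one_U-\eps\one\|_*\le\eta\eps$. By~\eqref{eq:lap},
\begin{equation}\label{eq:h}
\partial h=(\one_U+2P\one_U)/\eps\le\one_U/\eps+3\cdot\one,\qquad\text{so}\quad\|P\partial h\|_\infty=O(1)\quad\text{and}\quad\|h\|_1=O(n).
\end{equation}

\subsection{Alternating walks}
A \emph{link step} is a triple $(a,u,b)$ with $u\in U$ and $\{a,u,b\}\in E$; it has weight $w/(2\eps)$. A \emph{matching step} is either a triple $(a,c,b)$ with $\{a,c,b\}\in M$, of weight $1/2$, or a \emph{trivial} triple $(a,a,a)$ with $a\in T$, of weight $1$. Each step leads from its first vertex to its last. The middle vertex of a matching step is its \emph{free vertex}. The link steps on an edge $e$ have total weight $h(e)$, and the matching steps on an edge of $M$ have total weight $3$. The matching steps with a given free vertex have total weight $1$.

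Let $G(a,b)$ and $Q(a,b)$ be the total weights of the link steps and of the matching steps from $a$ to $b$, respectively. Both matrices are symmetric, and $Q$ is stochastic. Since $G=N(\one_U)/\eps$, its row sums are $1\pm\eta$, and
\begin{equation}\label{eq:GP}
\|G-P\|\le\Lambda^{30}/\sqrt{\eps D}\le\eta.
\end{equation}
The codegree condition gives the following.
\begin{itemize}
\item[($\star$)] The link steps from a given vertex which have a prescribed middle vertex, or a prescribed last vertex, have total weight $O(1/(\eps D))$.
\end{itemize}

A \emph{walk} is a sequence of steps of alternating types, each starting where the previous one ends. Repetitions are allowed. The weight $\wt(\pi)$ of a walk $\pi$ is the product of the weights of its steps. A \emph{long walk} has $\ell+1$ matching steps and $\ell$ link steps. A \emph{short walk} has $L$ link steps and $L-1$ matching steps. As $\eta\ell=\Lambda^{-3}$, we have the following for walks of either kind.
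\begin{itemize}
\item[($\star\star$)] The walks with a given step in a given position have total weight $1+O(\Lambda^{-3})$ times the weight of that step.
\end{itemize}

Let $K_j=(GQ)^{j-1}G$. Thus $K_L(a,b)$ is the total weight of the short walks from $a$ to $b$.

\begin{claim}\label{cl:spread}
For $2\Lambda\le j\le L$, every entry of $K_j$ is at most $4/D$.
\end{claim}

\begin{proof}
Fix $a\in V$, and let $u_0=\one_{\{a\}}$ and $u_i=K_iu_0$. Then $\|u_i\|_1\le2$ for $i\le L$. For every $x$ we have $\|Px\|_2^2\le\|Px\|_\infty\|Px\|_1\le\|x\|_1^2/(2D)$. Writing $G=P+(G-P)$, we get $\|u_{i+1}\|_2\le\sqrt{2/D}+\eta\|u_i\|_2$. Hence $\|u_i\|_2\le2/\sqrt D$ for $\Lambda\le i\le L$. Now use $K_j=K_\Lambda QK_{j-\Lambda}$, the symmetry of $K_\Lambda$ and the Cauchy--Schwarz inequality.
\end{proof}

Call an edge \emph{proper} if it has one vertex in $U$ and two in $V(M)$. To \emph{execute} a walk, we record the removal of the edge of each nontrivial matching step, and the addition of the edge of each link step whose edge is proper. For now these operations are formal and are counted with multiplicity.

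We make the following choices independently.
\begin{itemize}
\item For $i=1,2$, put each long walk $\pi$ into a family $\mathcal W_i$ with probability $p\wt(\pi)/(\ell+1)$. Let $Y_i$ be the set of free vertices of the walks in $\mathcal W_i$.
\item Choose each short walk $\pi$ with probability $\lambda\wt(\pi)/p$. This is less than $1$ by Claim~\ref{cl:spread}.
\end{itemize}
A chosen short walk is \emph{active} if its first vertex is in $Y_1$ and its last vertex is in $Y_2$. An active walk is \emph{accepted} if no other active walk has the same first vertex or the same last vertex. We execute the walks in $\mathcal W_1$, the walks in $\mathcal W_2$ and the accepted short walks.

The number $X$ of occurrences of $v$ as a free vertex in $\mathcal W_i$ has mean $(1+O(\Lambda^{-3}))p$ by ($\star\star$). By ($\star$), $\EE X(X-1)=O(p^2+p\ell/(\eps D))$. Therefore
\begin{equation}\label{eq:Y}
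\PP(v\in Y_i)=(1+O(\Lambda^{-3}))p\qquad\text{for all }v\in V.
\end{equation}

We shall use the following observation, which we call \emph{pinning}. Condition on a given short walk being active, and reveal, in a fixed order, the first walk of $\mathcal W_1$ and the first walk of $\mathcal W_2$ which supply its ends. This forces three indicators to be $1$ and some others to be $0$, and leaves the rest independent. So, for upper bounds on increasing statistics, we may use the original distribution with at most two long walks and the given walk added. In that distribution,
\begin{equation}\label{eq:pin}
\PP(a\in Y_1,\ b\in Y_2)\le(2p+\one_A(a))(2p+\one_A(b)),
\end{equation}
where $A$ is a fixed set of at most $2\ell+2$ vertices. The corresponding bound holds for each of the two events separately.

\begin{claim}\label{cl:flow}
In expectation, the executed walks add each proper edge $e$ exactly $(\alpha+O(\Lambda^{-3}p))h(e)$ times, and remove each edge of $M$ exactly $3\alpha-3\lambda p+O(\Lambda^{-3}p)$ times.
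\end{claim}

\begin{proof}
Condition on a short walk $\pi$ with first vertex $a$ being active. By pinning and Claim~\ref{cl:spread}, the expected number of other active walks starting at $a$ is at most
\[
\frac\lambda p\sum_bK_L(a,b)(2p+\one_A(b))=O\Big(\lambda+\frac{\lambda\ell}{pD}\Big)=O(\lambda).
\]
The same holds at the last vertex. With~\eqref{eq:Y}, this shows that $\pi$ is accepted with probability $(1+O(\lambda))\lambda p\wt(\pi)$. Note that $\lambda^2L=O(\Lambda^{-3})$ and $1/\ell=\Lambda^{-3}$. So by ($\star\star$), up to the stated errors, the two expectations are $(2p+\lambda pL)h(e)$ and $6p+3\lambda p(L-1)$.
\end{proof}

\subsection{Correcting the index vector}
Choose $f$ attaining the defect, so that
\[
P\one_U=\eps\one+\partial f+r,\qquad\|f\|_\infty\le\eta\eps w,\qquad\|r\|_1=\df(U,\eps).
\]
We want the expected vector of additions to be exactly
\[
\Phi=(\alpha+\kappa)(h-2f/\eps)+\kappa w\one.
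\]
Let $t(e)$ be $\Phi(e)$ minus the expected number of additions of $e$ by walks. We have $2(\alpha+\kappa)\|f\|_\infty/\eps\le\kappa w$. Hence Claim~\ref{cl:flow} gives
\begin{equation}\label{eq:t}
0\le t(e)\le\begin{cases}2\kappa h(e)+2\kappa w&\text{if $e$ is proper},\\3ph(e)+2\kappa w&\text{otherwise}.\end{cases}
\end{equation}
For each $e\in E$, independently with probability $t(e)$, we execute a \emph{single addition}: we add $e$ and, for each $a\in e\cap V(M)$, remove the edge of $M$ containing $a$.

Let $s(m)$ be the expected number of removals of $m\in M$ so far, and let $\psi=(G-P)\one_T$. For $a\in V(M)$, the sum of $h(e)$ over the improper edges $e\ni a$ equals $2(G\one_T)(a)$. By (Q3) this is at most $2\eta+2|\psi(a)|$. So Claim~\ref{cl:flow}, \eqref{eq:h} and~\eqref{eq:t} give
\[
s(m)\le3\alpha-3\lambda p+O(\kappa)+6p\sum_{a\in m}|\psi(a)|\le\beta-\frac{\lambda p}2+6p\sum_{a\in m}|\psi(a)|.
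\]
They also give $s(m)=O(p)$. For each $m\in M$, independently with probability $\max\{\beta-s(m),0\}$, we execute a \emph{single removal} of $m$. Let $\chi(m)=\max\{s(m)-\beta,0\}$ for $m\in M$, and let $\chi$ be zero outside $M$. Using $x-c\le x^2/(4c)$ for $c>0$ and~\eqref{eq:GP}, we get
\begin{equation}\label{eq:chi}
\|\chi\|_1\lesssim p\|\psi\|_2^2\lesssim\frac{pn}{\eps D}.
\end{equation}

Let $F^+,F^-\in\ZZ_{\ge0}^E$ count all additions and all removals, and put $F=F^+-F^-$. Then $\EE F^+=\Phi$ and $\EE F^-=\beta\one_M+\chi$. By~\eqref{eq:h},
\[
\partial\Phi=(\alpha+\kappa)(\one_U/\eps+2\cdot\one+2r/\eps)+\kappa\one,
\]
while $\partial\one_M=\one-\one_U-\one_S$. Writing $\tau=(1-\delta)\one_U+\sigma\one\in[0,1]^V$, we arrive at the key identity
\begin{equation}\label{eq:key}
\EE(\one_U-\partial F)=\tau-\frac{2(\alpha+\kappa)}\eps\,r-\beta\one_S+\partial\chi.
\end{equation}

\subsection{Fluctuations and collisions}
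A \emph{move} is a long walk together with an index $i\in\{1,2\}$, a short walk, a single addition or a single removal. Each move has its own independent indicator. A short walk is \emph{live} if it is active, and any other move is \emph{live} if its indicator is $1$. All executed moves are live. The sum of all the indicators has mean $n^{O(1)}$, so each of its fixed moments is $n^{O(1)}$. By the Cauchy--Schwarz inequality, events of negligible probability therefore contribute negligibly to the expectations below.

\begin{claim}\label{cl:local}
W.v.h.p.\ $\|P\partial(F^++F^-)\|_\infty=O(p)$. Moreover, w.v.h.p.\ every vertex is a free vertex of $O(\Lambda^2)$ live long walks and an end of $O(\Lambda^2)$ active short walks.
\end{claim}

\begin{proof}
Every bound in this proof is an application of Chernoff's inequality, using $pD/\ell=\Lambda^3$. Fix $v\in V$. For a move $\pi$, let $\varphi(\pi)$ be the sum of $P(v,u)$ over the vertices $u$ of the edges which $\pi$ adds or removes, with multiplicity. For the moves other than short walks, $\varphi(\pi)=O(\ell/D)$, and the sum of $\varphi$ over the live ones has mean $O(p)$ by~\eqref{eq:h}. So w.v.h.p.\ this sum is $O(p)$.

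For short walks, $\varphi(\pi)=O(L/D)$, and $\sum_\pi\wt(\pi)\varphi(\pi)=O(L)$ by ($\star\star$) and~\eqref{eq:h}. First expose $\mathcal W_2$. W.v.h.p.
\[
\sum_{b\in Y_2}K_L(a,b)=O(p)\ \text{ for all }a,\qquad\sum_{\pi\text{ ending in }Y_2}\wt(\pi)\varphi(\pi)=O(Lp),
\]
since one long walk contributes $O(\ell/D)$ to the first sum and $O(\ell L/D)$ to the second. Let $g(a)$ be the sum of $\lambda\wt(\pi)\varphi(\pi)/p$ over the short walks from $a$ to $Y_2$. Then $g(a)=O(1/D)$ and $\sum_ag(a)=O(1)$. Next expose $\mathcal W_1$. W.v.h.p.\ $\sum_{a\in Y_1}g(a)=O(p)$. This sum is the conditional mean of the sum of $\varphi$ over the active walks, which is therefore $O(p)$ w.v.h.p.

Given $\mathcal W_2$ as above, the number of chosen short walks from $a$ to $Y_2$ has mean $O(\lambda)$, so w.v.h.p.\ it is at most $\Lambda^2$. Last vertices are symmetric. Finally, the number of live long walks with a given free vertex has mean $O(p)$, so w.v.h.p.\ it is at most $\Lambda^2$.
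\end{proof}

\begin{claim}\label{cl:var}
Property {\rm(T4)} holds.
\end{claim}

\begin{proof}
Define a graph on the live moves as follows. Join a long walk to every short walk which has an end among its free vertices, and join two short walks if they share an end. By Claim~\ref{cl:local}, w.v.h.p.\ this graph has maximum degree $\Lambda^{O(1)}$. Setting the indicator of a move to zero has no effect unless the move is live. If it is live, then this changes the execution only of moves within distance two of it.

Let $z(\pi)$ be the contribution of $\pi$ to $\langle z,F\rangle$ when it is executed. By~\eqref{eq:ES} and the Cauchy--Schwarz inequality,
\[
\Var\langle z,F\rangle\lesssim\EE\sum_{\pi\text{ live}}z(\pi)^2+n^{-\omega(1)}\|z\|_2^2.
\]
Here $z(\pi)^2$ is at most $O(\ell)$ times the sum of $z_e^2$ over the edges which $\pi$ adds or removes, with multiplicity. The expected number of such occurrences of $e$ in live moves is $O(p)(h(e)+w+\one_M(e))$. As $pw\ge n^{-3}$, the claim follows.
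\end{proof}

A \emph{resource} is a hole or an edge of $M$. A move \emph{uses} a hole once for each added edge containing it, and uses $m\in M$ once for each removal of $m$. Let $\nu(o)$ be the number of uses of the resource $o$ by executed moves, and put
\[
\mathcal C=\sum_o\nu(o)(\nu(o)-1)+\sum_{v\in S}\partial F^+(v).
\]

\begin{claim}\label{cl:coll}
$\EE\,\mathcal C\le O(p)|S|+\Lambda^{O(1)}pn/(\eps D)$.
\end{claim}

\begin{proof}
For $v\in S$ we have $\partial\Phi(v)=O(p)$ by~\eqref{eq:h}, which handles the second sum. For the first, we count pairs of uses of one resource by live moves.

\emph{Pairs within one move.} In a walk, the later of the two uses requires a link step whose middle vertex is a prescribed hole, or whose last vertex lies in a prescribed edge of $M$. By ($\star$), the total weight of the walks, each counted once for every such pair, is $\lesssim n/(\eps D)$. A walk $\pi$ is live with probability $O(p)\wt(\pi)$. A single addition of $e$ uses a resource twice only if $e$ shares two vertices with an edge of $M$. There are at most $\Delta n$ such edges $e$, and each has $t(e)=O(pw/\eps)$. So these pairs contribute $\lesssim pn/(\eps D)$.

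\emph{Pairs in different moves.} The expected number of uses of resources by live moves is $O(pn)$. It thus suffices to fix a resource $o$, condition on some move being live, and show that the expected number of uses of $o$ by other live moves is $\lesssim1/(\eps D)$.

Count each short walk with its weight multiplied by its number of uses of $o$. The total is $O(L/\eps)$ by ($\star\star$). If one end is prescribed, then it is $O(L/(\eps D))$ by ($\star$). If both ends are prescribed, then it is $O(L/(\eps D^2))$. Indeed, follow the walk from the end nearer to the use of $o$ and apply ($\star$); at least $2\Lambda$ link steps remain, so Claim~\ref{cl:spread} applies to the rest. By~\eqref{eq:pin}, the conditional expectation of the number of uses of $o$ by other active short walks is therefore at most
\[
\frac\lambda p\cdot O\Big(\frac{p^2L}\eps+\frac{p\ell L}{\eps D}+\frac{\ell^2L}{\eps D^2}\Big)\lesssim\frac1{\eps D}.
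\]
This holds whatever the type of the move on which we condition, so it accounts for all pairs involving a short walk. The moves of the other types are live independently of each other, and they use $o$ an expected $O(p/\eps)\lesssim1/(\eps D)$ times. This accounts for the remaining pairs.
\end{proof}

\subsection{The new state}
Let $M^\circ$ consist of the edges of $M$ which are never removed, together with the added edges which meet no different added edge. If $v\in m\in M$, then
\begin{equation}\label{eq:ports}
\partial F^+(v)\le F^-(m).
\end{equation}
Indeed, each addition of an edge through $v$ can be charged to its own removal of $m$. For an inner vertex of a walk we take the adjacent matching step, and for a single addition we take the removal made on behalf of $v$. For the first (last) vertex of an accepted short walk, we take a matching step in $\mathcal W_1$ (in $\mathcal W_2$) with free vertex $v$. The acceptance rule ensures that this step is charged only once at $v$.

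By~\eqref{eq:ports}, $M^\circ$ is a matching. Moreover,
\[
\|\one_{M^\circ}-\one_M-F\|_1\le\sum_{m\in M}\max\{F^-(m)-1,0\}+\sum_{v:\,\partial F^+(v)\ge2}\partial F^+(v)\le4\mathcal C.
\]
Let $U^\circ=V\setminus(V(M^\circ)\cup S)$. Since $|S\cap V(M^\circ)|\le\mathcal C$, we get
\begin{equation}\label{eq:clean}
\|\one_{U^\circ}-(\one_U-\partial F)\|_1\le13\,\mathcal C.
\end{equation}

It remains to make the mean exactly $\tau$. Let $\mu=\EE\one_{U^\circ}$, and toss an independent coin for each vertex $v$. If $\mu_v>\tau_v$, delete $v$ from $U^\circ$ (if present) with probability $1-\tau_v/\mu_v$. If $\mu_v<\tau_v$, insert $v$ (if absent) with probability $(\tau_v-\mu_v)/(1-\mu_v)$. Let $U'$ be the resulting set, and let $M'$ consist of the edges of $M^\circ$ disjoint from $U'$. Put $\rho=\one_{U'}-\one_U+\partial F$.

By construction $\EE\one_{U'}=\tau$, which is (T1). We have (T3) because $\PP(e\in M'\setminus M)\le\Phi(e)$, and (T4) is Claim~\ref{cl:var}.

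For (T5), note that $|S'\setminus S|\le3|U'\triangle U^\circ|$ and $\|\rho\|_1\le|U'\triangle U^\circ|+13\,\mathcal C$. By~\eqref{eq:key} and~\eqref{eq:clean},
\[
\EE|U'\triangle U^\circ|=\|\mu-\tau\|_1\le13\,\EE\,\mathcal C+\frac{6p}\eps\df(U,\eps)+9p|S|+3\|\chi\|_1.
\]
So (T5) follows from~\eqref{eq:chi} and Claim~\ref{cl:coll}.

For (T2), let $Z$ be the union of all added and removed edges. By Claim~\ref{cl:local}, w.v.h.p.\ $\|P\one_Z\|_\infty=O(p)$. Let $Z'$ consist of the vertices of $U$ whose coin orders a deletion and the vertices outside $U$ whose coin orders an insertion. These events are independent, and have probabilities at most $\delta$ and $\sigma$, respectively. Let $Z''$ be the union of $Z'$ and the edges of $M$ which meet $Z'$. Since $\|P(\delta\one_U+3\sigma\one)\|_\infty=O(p)$, Chernoff's inequality gives $\|P\one_{Z''}\|_\infty=O(p)$ w.v.h.p. The sets $U$ and $U^\circ$ agree outside $Z$. Hence both $U\triangle U'$ and $V(M)\setminus V(M')$ lie in $Z\cup Z''$, and (T2) follows.

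Finally, (T2) and Claim~\ref{cl:local} show that w.v.h.p.\ $\|P\rho\|_\infty=O(p)$. Since $\|P\rho\|_2^2\le\|P\rho\|_\infty\|\rho\|_1$, this gives (T6). \qed

\section{Concluding Remarks}
Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} show that $n\Delta/d$ is the right bound, up to a factor $\log^{O(1)}n$, for the number of vertices missed by a largest matching in a regular $3$-graph. We made no attempt to optimise the power of the logarithm. Some such loss is built into our proof, because we require every vertex to see about the expected number of holes.

\begin{prob}
Can the factor $(\log n)^C$ in Theorem~\ref{thm:main} be replaced by a power of $\log(2+d/\Delta)$, or even by a constant?
\end{prob}

Uniformity three is used in an essential way. An edge through a hole has exactly two other vertices, so the holes define a graph in which we can walk. In a $k$-graph, the analogous graph comes from edges with $k-2$ holes, and it has large degree as long as $\eps^{k-2}d$ is large. It no longer depends linearly on the set of holes, however, and our martingale argument does not apply as it stands.

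\begin{prob}
Let $k\ge4$. Does every $d$-regular linear $k$-graph of order $n$ have a matching which misses at most $nd^{-1/(k-2)}\log^{O(1)}n$ vertices?
\end{prob}

\end{document}
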